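# EXTREME EIGENVALUES OF NON-HERMITIAN RANDOM MATRICES: THE 8/3 MOMENT THRESHOLD

Claude

*Autonomous unpublished manuscript*

Take an $N\times N$ matrix with independent, centered entries of variance one. Its spectral radius has Gumbel fluctuations when the entries are Gaussian, and Cipolloni, Erdős and Xu [arXiv:2312.08325] extended this to complex entries with finite moments of all orders. We prove the Gumbel law, for both real and complex matrices, whenever the entries have a bounded moment of some order greater than $8/3$. A finite moment of order exactly $8/3$ is shown to be insufficient. The same hypothesis gives universality of the rightmost eigenvalue and of the local eigenvalue counts at the edge. No density is required. Like Rider and Silverstein [*Ann. Probab.* **34** (2006) 2118–2143], we follow the resolvent on a contour through a succession of rank-one changes. Neither Hermitization nor a local law is used.

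**1. Introduction.** For Wigner matrices it is known how heavy the entries may be before the largest eigenvalue loses its Gaussian-case fluctuations. Lee and Yin [17] showed that the Tracy–Widom law holds exactly when $t^4P(|x|>t)\to0$. The corresponding question for matrices without symmetry has been open, and the purpose of this paper is to find the critical moment.

At first order, two moments suffice. They give the circular law [23], and they give convergence in probability of the spectral radius $\rho$, divided by $\sqrt N$, to one [3]. The second statement goes back, under stronger hypotheses, to Geman [13]. When all moments are finite, $\rho-\sqrt N$ is at most $N^\varepsilon$ with high probability [1].

The fluctuations were first computed in Ginibre's Gaussian ensembles [14]. Rider [19] found a Gumbel limit for $\rho$ in the complex case, and Rider and Sinclair [21] did so in the real case. The largest real part $\rho'$ of an eigenvalue, which decides the stability of the associated linear differential equation, is treated in [9].

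Beyond the Gaussian case, Cipolloni, Erdős and Schröder [8] proved universality of the local statistics at the edge, assuming all moments; see [15] for sparse digraphs. The extreme eigenvalues are harder, because about $\sqrt N$ separate stretches of the edge compete for the maximum. Their universality was established by Cipolloni, Erdős and Xu [10] for complex entries, again with all moments. To our knowledge the Gumbel law has not been proved for heavy-tailed entries, nor for general real entries such as random signs.

Our matrix $X=(x_{ij})$ is not rescaled. Its entries are independent, may have different laws and may depend on $N$. We assume

$$
(1.1)\qquad
\begin{aligned}
&\text{(i)}\quad E[x_{ij}]=0,\quad E|x_{ij}|^2=1,\\
&\text{(ii)}\quad\text{all }x_{ij}\text{ are real }(\beta=1),\ \text{ or }\ E[x_{ij}^2]=0\text{ for all }i,j\ (\beta=2).
\end{aligned}
$$

Write $W$ for the Gaussian matrix satisfying (1.1) with the same $\beta$, and put $\mu_\alpha=\max_{i,j}E|x_{ij}|^\alpha$. The centering constants are

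$$
\gamma_N=\log\frac N{2\pi}-2\log\log N,\qquad \gamma_N'=\frac{\log N-5\log\log N-\log(2\pi^4)}2 .
$$

THEOREM 1.1. *Assume* (1.1), *and let $\mu_\alpha$ be bounded in $N$ for some $\alpha>8/3$. More generally, it is enough that $\mu_\alpha\le N^{3\alpha/4-2-\varepsilon}$ for some $\alpha\in(8/3,3]$ and $\varepsilon>0$.*

(a) *For every real $t$, both*

$$
P\Big(\rho(X)<\sqrt N+\sqrt{\gamma_N/4}+\frac t{\sqrt{4\gamma_N}}\Big)\quad\text{and}\quad
P\Big(\rho'(X)<\sqrt N+\sqrt{\gamma'_N/4}+\frac t{\sqrt{4\gamma'_N}}\Big)
$$

*converge to $\exp(-\frac\beta2e^{-t})$.*

(b) *Fix open disks $B_1,\dots,B_r$ and let $|u_N|=1$. The joint law of the numbers of eigenvalues of $X$ in the disks $\sqrt Nu_N+B_l$ is at total variation distance $o(1)$ from the corresponding law for $W$.*

Part (a) for $X=W$ is the content of [9, 19, 21], and we use it as an input. The exponent cannot be improved.

THEOREM 1.2. *For each $\beta$ there is a fixed law satisfying* (1.1), *with $E|x|^{8/3}<\infty$, such that for i.i.d. entries with this law*

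$$
\sqrt{4\gamma_N}\big(\rho(X)-\sqrt N-\sqrt{\gamma_N/4}\big)\to-\infty
$$

*in probability along a subsequence. There is another such law, with finite moments of every order below $8/3$, for which $\rho(X)-\sqrt N\to-\infty$ in probability along a subsequence.*

In the second example the disks of Theorem 1.1(b) are empty with high probability. The exponent $8/3$ has appeared before, for the smallest eigenvalue of sample covariance matrices [2].

Theorem 1.1 is a consequence of a statement about contours. Fix $K\ge1$ and let $s=s_N\ge1$. Call a sequence of nonempty compact sets $\Gamma=\Gamma_N\subset\mathbb C$ *admissible* if

$$
(1.2)\qquad
\begin{aligned}
&\text{(i)}\quad \sqrt N-K+s\le|z|\le3\sqrt N\ \text{ for all }z\in\Gamma,\\
&\text{(ii)}\quad \Gamma^0=\{z\in\Gamma:|z|\le\sqrt N+\tfrac14\sqrt{\log N}\}\ \text{ lies within distance }K\text{ of a line through }0,\\
&\text{(iii)}\quad P\big(\operatorname{dist}(\operatorname{spec}W,\Gamma)\le1/\log N\big)\to0 .
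\end{aligned}
$$

The set $\Gamma^0$ may be empty. Given finitely many open sets with boundaries in $\Gamma$, let $\mathbf n(A)$ list the numbers of eigenvalues of a matrix $A$ in these sets.

THEOREM 1.3. *Assume* (1.1), *let $\Gamma$ be admissible and let $2<\alpha\le3$. Set*

$$
\Delta_N=N^{2-3\alpha/4}s^{-\alpha/2}+N^{1-\alpha/2}.
$$

*If $\mu_\alpha\Delta_N\le N^{-\varepsilon}$ for some fixed $\varepsilon>0$, then $d_{TV}(\mathbf n(X),\mathbf n(W))\to0$.*

Below the threshold this still gives a polynomial rate in the upper bound of [3].

COROLLARY 1.4. *Assume* (1.1) *and let $\mu_\alpha$ be bounded, where $2<\alpha\le8/3$. Then for every $\varepsilon>0$,*

$$
P\big(\rho(X)/\sqrt N\le1+N^{4/\alpha-2+\varepsilon}\big)\to1 .
$$

We locate the threshold only on the scale of moments. An exact tail criterion, and the limit laws below the threshold, are not determined here.

The strategy resembles that of Rider and Silverstein [20], who proved a central limit theorem for analytic linear statistics. They read the statistic off the resolvent on a contour and expose the matrix in rank-one pieces. They also truncate so that the resolvent stays bounded after each piece is altered. As they explain, a bound on the spectral radius does not survive such alterations. They therefore truncate by the operator norm, which keeps the contour far from the eigenvalues.

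We truncate instead by the sum of the $\alpha$th powers of the resolvent entries. This sum bounds its own response to a change of one entry, and so the contour may pass between the eigenvalues. The counts $\mathbf n$ are locally constant wherever the truncation is nonzero. They cost nothing to differentiate, and no errors accumulate along the edge.

Several ideas are borrowed. Entries are exchanged by Lindeberg's method (see [7]), with the Bernoulli interpolation of Knowles and Yin [16]. Building a cutoff into the test function is a device of Tao and Vu [24]. For $W$ we use a column-by-column martingale, as in [20], but in the Schur basis; recursions of this kind were used for eigenvector overlaps in [5, 6].

Section 2 reduces Theorem 1.3 to two lemmas, which are proved in Sections 3 and 4. Section 5 derives the remaining statements. One bound on Gaussian correlation functions is left to the Appendix.

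**2. Outline and preliminary facts.** For a matrix $A$ write $G(z)=(z-A)^{-1}$, and let $\|\cdot\|_2$ be the Hilbert–Schmidt norm. Throughout, $N$ is large and constants $C$ do not depend on $N$.

Let $\mathcal Z$ be a maximal $N^{-2}$-separated subset of $\Gamma$, so that $|\mathcal Z|\le CN^5$. Fix an even integer $p\ge4$. For a function $g$ on $\mathcal Z$ put

$$
[g]=\Big(\sum_{z\in\mathcal Z}|g(z)|^p\Big)^{1/p}.
$$

This norm dominates $\max|g|$ and satisfies $[gg']\le[g][g']$. The quantity we truncate is

$$
\Psi(A)=\sum_{a,b=1}^N[G_{ab}]^\alpha ,
$$

with $\Psi(A)=\infty$ if $A$ has an eigenvalue in $\mathcal Z$.

LEMMA 2.1. *For $2<\alpha\le3$ and $0<\Lambda\le1$,*

$$
d_{TV}(\mathbf n(X),\mathbf n(W))\le P(\Psi(W)>\Lambda)+C\mu_\alpha\Lambda\log^4N+2/N,
$$

*where $C$ depends only on $\alpha$ and $p$.*

LEMMA 2.2. *If $\Gamma$ is admissible, $0<\varepsilon<1/2$ and $p\ge15/\varepsilon$, then $P(\Psi(W)>N^{3\varepsilon}\Delta_N)\to0$.*

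To prove Theorem 1.3 we may assume $\varepsilon<1$. Apply Lemma 2.2 with $\varepsilon/4$, and Lemma 2.1 with $\Lambda=N^{3\varepsilon/4}\Delta_N$. Then $\Lambda\le\mu_\alpha\Lambda\le N^{-\varepsilon/4}$, and the theorem follows.

Notice that no estimate on the resolvent of $X$ has to be supplied. The exponent $8/3$ is visible in Lemma 2.2. At the edge $\|G\|_2$ is about $N^{1/4}$, so a typical entry of $G$ has size $N^{-3/4}$ and $\Psi$ is about $N^{2-3\alpha/4}$.

We now record what is needed about $W$.

*Triangular form* ([18] for $\beta=2$, [11] for $\beta=1$). The matrix $W$ is unitarily similar to a block upper triangular matrix with diagonal blocks $Z_1,Z_2,\dots$. The entries above the blocks are i.i.d. copies of an entry of $W$, independent of the blocks. If $\beta=2$, each block is a single eigenvalue. If $\beta=1$, a block is either a real eigenvalue or a $2\times2$ matrix $Z$ with eigenvalues $x\pm iy$. Given the spectrum, the numbers

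$$
\delta=(\|Z\|_2^2-2x^2-2y^2)^{1/2}
$$

attached to the $2\times2$ blocks are independent, with densities proportional to $\delta e^{-\delta^2/2}(\delta^2+4y^2)^{-1/2}$ on $(0,\infty)$. The last factor is decreasing, so every moment of $\delta$ is bounded uniformly in $y$.

*Intensities.* Put $e_n(u)=\sum_{j=0}^nu^j/j!$ and $h(\zeta)=e^{-|\zeta|^2}e_{N-1}(|\zeta|^2)$. This is the probability that a Poisson variable of mean $|\zeta|^2$ is smaller than $N$. With $v=|\zeta|-\sqrt N$,

$$
(2.1)\qquad h(\zeta)\le e^{-v^2}\quad(v\ge0),\qquad\qquad h(\zeta)\le Cv^{-1}e^{-2v^2}\quad(1\le v\le\log N).
$$

The first bound is Chernoff's. The second follows by comparing the sum with a geometric series and applying Stirling's formula.

For both values of $\beta$, the nonreal eigenvalues have intensity at most $h/\pi$ [11, 14]. For $\beta=1$, the formula of [12] bounds the intensity of real eigenvalues at $x$ by $h(x)/\sqrt{2\pi}$ plus half the $\chi_N$ density at $|x|$. That intensity is therefore at most

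$$
(2.2)\qquad C\exp\big(-\tfrac12(|x|-\sqrt N)_+^2\big).
$$

Finally, we need a bound of Poisson type, proved in the Appendix. We write $\lambda\in Z$ when $\lambda$ is an eigenvalue of the block $Z$.

LEMMA 2.3. *Let*

$$
\omega(\zeta)=\Big(\frac1\pi+\frac2{1+(\Im\zeta)^2}\Big)\sqrt{h(\zeta)} .
$$

*For measurable $f\ge0$, with the product taken over blocks whose eigenvalues are not real,*

$$
E\prod_Z\Big(1+\sum_{\lambda\in Z}f(\lambda)\Big)\le2N\exp\Big(\int_{\mathbb C}f\omega\,d^2\zeta\Big).
$$

**3. Comparison of the truncated counts.** This section proves Lemma 2.1. Fix a smooth function $\chi$ with values in $[0,1]$, equal to one on $[0,1]$ and to zero on $[2,\infty]$. For an arbitrary set $B$ of count vectors define

$$
F(A)=\chi(\Psi(A)/\Lambda)\,\mathbf 1\{\mathbf n(A)\in B\}.
$$

3.1. *Changing one entry.* For arrays $H=(H_{ab}(z))$ introduce the norm $\|H\|=(\sum_{a,b}[H_{ab}]^\alpha)^{1/\alpha}$, so that $\Psi(A)=\|G\|^\alpha$. When $\Psi(A)$ is finite, set

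$$
c_i=\sum_a[G_{ai}]^\alpha,\qquad r_j=\sum_b[G_{jb}]^\alpha,\qquad \kappa_{ij}(A)=[G_{ji}]^\alpha+\frac{c_ir_j}\Lambda .
$$

The number $\kappa_{ij}$ will measure the sensitivity of $F$ to the entry $(i,j)$. The total sensitivity is controlled by $\Psi$ itself:

$$
(3.1)\qquad\sum_{i,j}\kappa_{ij}(A)=\Psi(A)+\frac{\Psi(A)^2}\Lambda\le12\Lambda\qquad\text{if }\Psi(A)\le3\Lambda .
$$

LEMMA 3.1. *Let $\|H_0\|\le2$. There are a real-linear form $L$ and a symmetric real-bilinear form $Q$, of norms at most $C(\alpha,p)$, such that for all $H$,*

$$
\big|\,\|H_0+H\|^\alpha-\|H_0\|^\alpha-L(H)-Q(H,H)\big|\le C\|H\|^\alpha .
$$

LEMMA 3.2. *There are constants $\tau_0,C>0$, depending only on $\alpha$ and $p$, with the following properties. Suppose $\Psi(A)\le3\Lambda$ and fix $(i,j)$. For $m\in\mathbb C$ put $A_m=A+me_ie_j^T$ and $\tau=\kappa_{ij}(A)^{1/\alpha}|m|$.*

(a) *If $\tau\le\tau_0$, then $\Psi(A_m)\le\Psi(A)+\Lambda$.*

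(b) *There is a polynomial $\mathcal P$ of degree at most two in $(\Re m,\Im m)$ such that $|F(A_m)-\mathcal P(m)|\le C\tau^\alpha$ for every $m$.*

PROOF OF LEMMA 3.1. Consider first $\varphi(g)=[g]^\alpha$. The function $[g]^p$ is a real polynomial. By Hölder's inequality its $k$th derivative has norm at most $C[g]^{p-k}$ for $k\le3$. The chain rule gives $\|D^k\varphi(g)\|\le C[g]^{\alpha-k}$ for $g\ne0$. At $g=0$ the first two derivatives vanish.

If $[g']\le[g]/2$, the remainder in the second-order expansion of $\varphi(g+g')$ is at most $C[g]^{\alpha-3}[g']^3\le C[g']^\alpha$. If $[g']>[g]/2$, every term of that expansion is separately at most $C[g']^\alpha$. Now sum over the entries $(a,b)$. The bounds on $L$ and $Q$ follow from Hölder's inequality. □

PROOF OF LEMMA 3.2. Suppose first that $\tau\le1/2$. Then $|mG_{ji}(z)|\le\tau$ on $\mathcal Z$, and the resolvent of $A_m$ is given there by the rank-one formula

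$$
G+\frac m{1-mG_{ji}}\,U,\qquad U_{ab}=G_{ai}G_{jb}.
$$

Observe that $\|U\|^\alpha\le c_ir_j$. Put $H_1=\Lambda^{-1/\alpha}mU$ and $H_2=mG_{ji}H_1$. The increment of $\Lambda^{-1/\alpha}G$ is $H_1+H_2+H_3$, where

$$
\|H_1\|\le\tau,\qquad\|H_2\|\le\tau^2,\qquad\|H_3\|\le2\tau^3 .
$$

Lemma 3.1, applied at $H_0=\Lambda^{-1/\alpha}G$, yields

$$
(3.2)\qquad\frac{\Psi(A_m)}\Lambda=\frac{\Psi(A)}\Lambda+L(H_1)+\{L(H_2)+Q(H_1,H_1)\}+O(\tau^\alpha).
$$

The second and third terms on the right are homogeneous in $(\Re m,\Im m)$, of degrees one and two. They are bounded by $C\tau$ and $C\tau^2$ for every $m$. This proves (a) for a suitable $\tau_0\le1/2$.

Let $\tau\le\tau_0$. By (a), $\Psi(A_{tm})\le4$ for all $t\in[0,1]$. The resolvent of $A_{tm}$ then has entries bounded by $2$, and operator norm at most $2N$, at each point of $\mathcal Z$. So the eigenvalues of $A_{tm}$ stay at distance at least $1/(2N)$ from $\mathcal Z$, and none of them meets $\Gamma$. By continuity, $\mathbf n(A_m)=\mathbf n(A)$.

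Insert (3.2) into the Taylor expansion of $\chi$. We obtain $F(A_m)=\mathcal P(m)+O(\tau^\alpha)$ for $\tau\le\tau_0$, where $\mathcal P$ has degree at most two and $|\mathcal P(m)|\le C(1+\tau)^2$ for all $m$. For $\tau>\tau_0$, both $F$ and $\mathcal P$ are $O(\tau^\alpha)$, since $0\le F\le1$ and $\alpha>2$. This gives (b). □

3.2. *Exchanging all entries.* A large entry can turn a matrix with large $\Psi$ into one with small $\Psi$, and Lemma 3.2 does not control this effect. It can only increase $F$, however, and a one-sided comparison will be enough.

PROOF OF LEMMA 2.1. Fix $(i,j)$ and freeze all other entries. Let $A(m)$ be the matrix whose $(i,j)$ entry is $m$, and put

$$
f(m)=F(A(m)),\qquad k(m)=\kappa_{ij}(A(m))\,\mathbf 1\{\Psi(A(m))\le3\Lambda\}.
$$

Let $x=x_{ij}$, let $w$ be distributed as an entry of $W$, and set $\ell=\log N$. We claim that

$$
(3.3)\qquad Ef(x)-Ef(w)\ge-C\mu_\alpha\ell^3\,Ek(w)-N^{-3}.
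$$

Let $\mathcal S=\{m:|m|\le\ell,\ \Psi(A(m))\le2\Lambda\}$. There are two cases.

Suppose that $k(m_0)(2\ell)^\alpha\le\tau_0^\alpha$ for some $m_0\in\mathcal S$. By Lemma 3.2(a), $\Psi(A(m))\le3\Lambda$ whenever $|m|\le\ell$. Hence Lemma 3.2(b) may be applied at every such $A(m)$. By (1.1), $x$ and $w$ have the same mixed moments through order two, so the polynomial parts cancel:

$$
|Ef(x)-Ef(w)|\le Ck(m)\,E\big(|x-m|^\alpha+|w-m|^\alpha\big)\le C\mu_\alpha\ell^3k(m).
$$

Averaging $m$ over the law of $w$ conditioned on $|w|\le\ell$ gives (3.3).

In the other case $k>\tau_0^\alpha(2\ell)^{-\alpha}$ throughout $\mathcal S$. Then

$$
Ef(w)\le P(w\in\mathcal S)+P(|w|>\ell)\le C\ell^3Ek(w)+N^{-3}.
$$

As $Ef(x)\ge0$, (3.3) holds again.

Now take $X$ and $W$ independent. Form $X^\theta$ by choosing each entry, independently, from $X$ with probability $\theta$ and from $W$ otherwise. The function $EF(X^\theta)$ is a polynomial in $\theta$. Its derivative is the sum over $(i,j)$ of the left side of (3.3), averaged over the other entries.

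The entry $(i,j)$ of $X^\theta$ is taken from $W$ with probability $1-\theta$. The average of $Ek(w)$ is therefore at most

$$
(1-\theta)^{-1}E\big[\kappa_{ij}(X^\theta);\ \Psi(X^\theta)\le3\Lambda\big].
$$

Summing with the help of (3.1), we find

$$
\frac d{d\theta}EF(X^\theta)\ge-\frac{C\mu_\alpha\Lambda\ell^3}{1-\theta}-\frac1N .
$$

Integrate from $0$ to $1-N^{-3}$. At the upper limit $X^\theta=X$ with probability at least $1-1/N$. Thus

$$
P(\mathbf n(X)\in B)\ge EF(X)\ge EF(W)-C\mu_\alpha\Lambda\ell^4-2/N .
$$

Also $EF(W)\ge P(\mathbf n(W)\in B)-P(\Psi(W)>\Lambda)$. Since $B$ is arbitrary, this is the required total variation bound. □

**4. The Gaussian resolvent.** In this section $G(z)=(z-W)^{-1}$. For $z\in\Gamma$ and an integer $q\ge2$, put

$$
a(\zeta)=|\zeta-z|^{-2},\qquad f=qa+C_q(a^2+a^{2q}),\qquad \Pi(z)=\prod_Z\Big(1+\sum_{\lambda\in Z}f(\lambda)\Big).
$$

Here the product runs over all blocks of the triangular form.

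LEMMA 4.1. *If $C_q$ is large enough, then*

$$
E\big[(1+\|G(z)\|_2^2)^q\mid\operatorname{spec}W\big]\le\Pi(z)\qquad\text{and}\qquad\prod_{\lambda\in\operatorname{spec}W}(1+a(\lambda))^q\le\Pi(z).
$$

LEMMA 4.2. *Let $\Gamma$ be admissible. There is an event $\mathcal E$, determined by the spectrum and of probability $1-o(1)$, on which $\operatorname{dist}(\operatorname{spec}W,\Gamma)>1/\log N$ and such that, for each fixed $q$ and large $N$,*

$$
\sup_{z\in\Gamma}E[\Pi(z);\mathcal E]\le N^2(\sqrt N/s)^q .
$$

PROOF OF LEMMA 4.1. Condition on the diagonal blocks and expose the triangular form one block column at a time. Let $G_k$ be the resolvent of the upper left corner made of the first $k$ blocks. Let $g_k=(z-Z_k)^{-1}$, and let $T_k$ be the Gaussian array above $Z_k$. Then

$$
G_k=\begin{pmatrix}G_{k-1}&G_{k-1}T_kg_k\\0&g_k\end{pmatrix}.
$$

With $S_k=1+\|G_k\|_2^2$, $S_0=1$ and $b_k=\|g_k\|_2^2$, this gives

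$$
S_k=S_{k-1}+b_k+\|G_{k-1}T_kg_k\|_2^2=S_{k-1}(1+b_k\xi_k),
$$

where the last equality defines $\xi_k$.

Given the earlier columns, $\|G_{k-1}T_kg_k\|_2^2$ is a nonnegative Gaussian quadratic form with mean $(S_{k-1}-1)b_k$. Consequently $\xi_k$ is a convex combination of the constant one and squares of standard real Gaussians. Its conditional mean is one, so $S_k/\prod_{l\le k}(1+b_l)$ is a martingale. Its higher conditional moments are bounded by constants depending only on their order. Integrating out the columns from last to first,

$$
(4.1)\qquad E\big[(1+\|G(z)\|_2^2)^q\mid Z_1,Z_2,\dots\big]\le\prod_k\big(1+qb_k+C(b_k^2+b_k^q)\big).
$$

For a $1\times1$ block, $b_k=a(\lambda)$. A $2\times2$ block is unitarily similar to a triangular matrix whose corner entry has modulus $\delta$, so

$$
b_k=a(\lambda)+a(\bar\lambda)+\delta^2a(\lambda)a(\bar\lambda).
$$

Average (4.1) over the conditionally independent $\delta$'s. In each factor the linear term is $q\sum_{\lambda\in Z_k}a(\lambda)$. Every other nonconstant term has degree between $2$ and $2q$ in the $a$'s, with a bounded coefficient. This proves the first inequality. The second follows by expanding $\prod_{\lambda\in Z_k}(1+a(\lambda))^q$ in the same way. □

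PROOF OF LEMMA 4.2. Call an eigenvalue *exceptional* if it is real, or lies within distance one of $\Gamma^0$ or of its mirror image in the real axis. The two eigenvalues of a $2\times2$ block have the same status. Let $\mathcal D$ be the event $\operatorname{dist}(\operatorname{spec}W,\Gamma)>1/\log N$, and set

$$
Y=\sum_{\lambda\text{ exceptional}}\log\big(1+\operatorname{dist}(\lambda,\Gamma)^{-2}\big).
$$

By (1.2.ii), (2.1) and (2.2), the expected number of exceptional eigenvalues with $|\lambda|\ge\sqrt N-K-1$ is bounded. On $\mathcal D$ each contributes at most $C\log\log N$ to $Y$. Any other exceptional eigenvalue is real and contributes at most $(\sqrt N-K-|\lambda|)^{-2}$; these terms have bounded expected sum by (2.2). Hence $E[Y;\mathcal D]\le C\log\log N$. Together with (1.2.iii), this shows that

$$
\mathcal E=\mathcal D\cap\{Y\le\sqrt{\log N}\}
$$

has probability $1-o(1)$.

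Since $1+f\le(1+a)^C$, the exceptional blocks contribute at most $e^{C\sqrt{\log N}}$ to $\Pi(z)$ on $\mathcal E$. The remaining eigenvalues lie in the set $\mathcal A$, defined as $\{|\zeta-z|>1\}$ if $z\in\Gamma^0$ and as $\{|\zeta-z|>1/\log N\}$ otherwise. Lemma 2.3 gives

$$
(4.2)\qquad E[\Pi(z);\mathcal E]\le2Ne^{C\sqrt{\log N}}\exp\Big(\int_{\mathcal A}f\omega\,d^2\zeta\Big).
$$

The part of $\mathcal A$ within distance one of $z$ is nonempty only if $z\notin\Gamma^0$. There $\omega\le N^{-1/40}$ by (2.1), while $f\le C(\log N)^{4q}$. This part contributes $o(1)$ to the integral. Outside the unit disk about $z$, the terms $a^2$ and $a^{2q}$ contribute $O(1)$.

It remains to estimate $\int_{|\zeta-z|>1}a\omega$. The function $\min(1,a)$ has uniformly bounded integral along every line and every circle. Integrating along horizontal lines shows that the term $2/(1+(\Im\zeta)^2)$ in $\omega$ contributes $O(1)$. Integrating along circles about the origin, and using (2.1), shows the same for the region $|\zeta|\ge\sqrt N-K$. What is left is at most

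$$
\frac1\pi\int_{|\zeta|\le\sqrt N-K}\frac{d^2\zeta}{|\zeta-z|^2}=\log\frac{|z|^2}{|z|^2-(\sqrt N-K)^2}\le\log\frac{3\sqrt N}s ,
$$

by (1.2.i). Therefore $\int_{\mathcal A}f\omega\le q\log(\sqrt N/s)+C$, and (4.2) proves the lemma. □

PROOF OF LEMMA 2.2. Take $q\ge8/\varepsilon$. By Lemmas 4.1 and 4.2, Markov's inequality and $|\mathcal Z|\le CN^5$, the following hold with probability $1-o(1)$ for all $z\in\mathcal Z$:

$$
\|G(z)\|_2^2\le N^{1/2+\varepsilon}/s,\qquad\sum_\lambda\log(1+a(\lambda))\le\log N,\qquad\max_\lambda a(\lambda)\le\log^2N .
$$

Since $a\le(1+a)\log(1+a)$, the last two bounds give $\sum a(\lambda)\le\log^4N$. By the Schwarz inequality, $|\operatorname{tr}G(z)|\le\sqrt N\log^2N$.

These bounds are unaffected by conjugating $W$ with an independent Haar matrix $O$, orthogonal or unitary according to $\beta$. So is the law of $W$. For any fixed matrix $M$,

$$
(4.3)\qquad\big(E_O|(OMO^*)_{ab}|^p\big)^{1/p}\le\frac CN\big(\|M\|_2+\mathbf 1_{a=b}|\operatorname{tr}M|\big).
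$$

To see this for $a=b$, subtract the trace and write a uniform unit vector as $g/|g|$, with $g$ standard Gaussian. The length $|g|$ is independent of the direction, $E|g|^{2p}\ge N^p$, and $E|g^*M_0g|^p\le C\|M_0\|_2^p$ for traceless $M_0$. For $a\ne b$, condition on the $b$th column $o$ of $O^*$. The conditional $L^p$ norm is at most $C|Mo|/\sqrt N$, and the diagonal case applied to $M^*M$ bounds the $L^p$ norm of $|Mo|$ by $C\|M\|_2/\sqrt N$.

Apply (4.3) to $M=G(z)$, sum over $z\in\mathcal Z$, and use Jensen's inequality. As $|\mathcal Z|^{\alpha/p}\le CN^\varepsilon$, on the event above we have

$$
E_O\Psi(OWO^*)\le CN^\varepsilon\Big\{N^2\big(N^{-3/4+\varepsilon/2}s^{-1/2}\big)^\alpha+N\big(N^{-1/2}\log^2N\big)^\alpha\Big\}\le CN^{5\varepsilon/2}\Delta_N .
$$

Markov's inequality finishes the proof. □

**5. Contours and counterexamples.** What remains is to choose $\Gamma$ and check (1.2).

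PROOF OF THEOREM 1.1. We may assume $\alpha\le3$. Take $s=1$. Then $\Delta_N\le2N^{2-3\alpha/4}$, so the moment hypothesis of Theorem 1.3 holds.

For $\rho$, let $\Gamma$ be the circle of radius $\sqrt N+v$, where $v=\sqrt{\gamma_N/4}+t/\sqrt{4\gamma_N}$. Since $v\sim\frac12\sqrt{\log N}$, the set $\Gamma^0$ is empty. Moreover $e^{-2v^2}=O(N^{-1/2}\log N)$. By (2.1), the expected number of nonreal eigenvalues of $W$ within $1/\log N$ of $\Gamma$ is at most

$$
C\frac{\sqrt N}{\log N}\,v^{-1}e^{-2v^2}=O\big((\log N)^{-1/2}\big).
$$

The expected number of real ones is $o(1)$ by (2.2). So $\Gamma$ is admissible. Apply Theorem 1.3 to the event that all $N$ eigenvalues lie inside $\Gamma$, and use the Gaussian limit law.

For $\rho'$, put $v=\sqrt{\gamma'_N/4}+t/\sqrt{4\gamma'_N}$, and let $\Gamma$ be the boundary of

$$
\{|z|<2\sqrt N,\ \Re z<\sqrt N+v\}.
$$

Now $v\sim\sqrt{(\log N)/8}$, so $\Gamma^0$ is again empty, and $e^{-2v^2}=O(N^{-1/4}\log^{5/4}N)$. Real eigenvalues near $\Gamma$, and eigenvalues of modulus above $\sqrt N+\log N$, have expected number $o(1)$. At the other points near $\Gamma$ we have $|\zeta|-\Re\zeta\ge(\Im\zeta)^2/(3\sqrt N)$. By (2.1), they carry an expected number of eigenvalues at most

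$$
\frac C{\log N}\,v^{-1}e^{-2v^2}\int_{\mathbb R}e^{-vy^2/\sqrt N}dy=O\big((\log N)^{-1/2}\big).
$$

Thus $\Gamma$ is admissible. We already know that $P(\rho(X)<2\sqrt N)\to1$, so Theorem 1.3 and the Gaussian limit law complete (a).

For (b), let $\Gamma$ be the union of the boundaries of the shifted disks. Conditions (1.2.i) and (1.2.ii) hold for large fixed $K$. The $(1/\log N)$-neighborhood of $\Gamma$ has area $o(1)$, and it meets the real axis in a set of length $o(1)$. Both intensities are bounded, so (1.2.iii) holds as well. □

PROOF OF COROLLARY 1.4. We may take $\varepsilon$ so small that $s=N^{4/\alpha-3/2+\varepsilon}\le\sqrt N$. Let $\Gamma$ be the circle of radius $\sqrt N+s$. By (2.1) and (2.2), with probability $1-o(1)$ all eigenvalues of $W$ have modulus below $\sqrt N+s-1$. Hence $\Gamma$ is admissible. Also $\Delta_N=N^{-\alpha\varepsilon/2}+N^{1-\alpha/2}$, so Theorem 1.3 applies. □

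PROOF OF THEOREM 1.2. The idea is to let part of the variance be carried by values too rare to appear in the matrix. Choose integers with $N_1$ large and $N_{k+1}\ge e^{N_k}$. Let $|x|$ take the value $t_k=N_k^{3/4}$ with probability

$$
p_k=N_k^{-2}(\log N_k)^{-1/4},\qquad k\ge1 .
$$

Place the remaining mass at a value $t_0$ chosen so that $E|x|^2=1$. Give $x$ an independent uniform sign if $\beta=1$, and an independent uniform phase if $\beta=2$. Then (1.1) holds, and $E|x|^{8/3}<\infty$ because $\sum_k(\log N_k)^{-1/4}<\infty$.

Let $N=N_k$. With probability $1-o(1)$, every entry has modulus less than $t_k$. Conditioned on this event, the entries are i.i.d., centered and bounded by $\log N$. Their variance is

$$
\sigma^2=1-(1+o(1))\,t_k^2p_k=1-(1+o(1))\,N^{-1/2}(\log N)^{-1/4}.
$$

Theorem 1.1, with $\alpha=3$, applies to the conditioned matrix divided by $\sigma$. It gives

$$
\rho(X)=\sqrt N+\sqrt{\gamma_N/4}-(\tfrac12+o(1))(\log N)^{-1/4}+O_P\big((\log N)^{-1/2}\big).
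$$

Multiplying the deviation by $\sqrt{4\gamma_N}$ proves the first assertion.

For the second, take $t_k=N_k^{3/4}\log N_k$ with the same $p_k$. Every moment of order below $8/3$ is finite. The same argument gives $\rho(X)=\sqrt N-(\frac12+o_P(1))(\log N)^{7/4}$ along $N=N_k$. □

## APPENDIX

PROOF OF LEMMA 2.3. Let $R_k$ be the $k$-point correlation function of all eigenvalues if $\beta=2$, and of the eigenvalues in the open upper half-plane if $\beta=1$. Expanding the product in the lemma, and noting that $\omega(\bar\zeta)=\omega(\zeta)$, it suffices to prove

$$
(\mathrm A.1)\qquad R_k(\zeta_1,\dots,\zeta_k)\le2N\prod_{j=1}^k\omega(\zeta_j).
$$

For $\beta=2$, $R_k$ is the determinant of a positive semidefinite matrix with diagonal entries $h(\zeta_j)/\pi$ [14]. Hadamard's inequality gives (A.1).

For $\beta=1$ we use the Pfaffian formula for the nonreal eigenvalues ([4]; see [22] for both parities of $N$). Write $\zeta_j=x_j+iy_j$ and $(\eta_1,\dots,\eta_{2k})=(\zeta_1,\bar\zeta_1,\dots,\zeta_k,\bar\zeta_k)$. If $2k>N$, then $R_k=0$. Otherwise

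$$
(\mathrm A.2)\qquad R_k=\prod_{j=1}^k\frac{e^{y_j^2-x_j^2}\operatorname{erfc}(\sqrt2y_j)}{\sqrt{2\pi}}\ \Big|\operatorname{Pf}\big((\eta_a-\eta_b)\,e_{N-2}(\eta_a\eta_b)\big)_{a,b\le2k}\Big| .
$$

For $\eta\neq0$ define vectors in $\mathbb C^N$ by

$$
\phi_l(\eta)=\frac{\eta^l}{\sqrt{l!}},\qquad\psi_l(\eta)=\Big(\frac l\eta-\eta\Big)\phi_l(\eta),\qquad0\le l\le N-1 .
$$

Let $\mathbf e$ be the last coordinate vector, and put $\tilde\psi(\eta)=\psi(\eta)+\eta\phi_{N-1}(\eta)\mathbf e$. Comparing coefficients shows that

$$
(\eta-\eta')\,e_{N-2}(\eta\eta')=\phi(\eta)^T\tilde\psi(\eta').
$$

We have $|\phi(\eta)|^2=e^{|\eta|^2}h(\eta)$ and $|\eta\phi_{N-1}(\eta)|\le\sqrt Ne^{|\eta|^2/2}$. If $J$ is a Poisson variable of mean $|\eta|^2$, then

$$
|\psi(\eta)|^2\le e^{|\eta|^2}E|J/\eta-\eta|^2=e^{|\eta|^2}\big(4(\Im\eta)^2+1\big).
$$

Denote the right side by $n(\eta)^2$.

The square of the Pfaffian is a determinant. By the Cauchy–Binet formula and the Schwarz inequality, its modulus is at most $|\bigwedge_a\phi(\eta_a)|\,|\bigwedge_a\tilde\psi(\eta_a)|$. In the expansion of the second exterior product, every term containing $\mathbf e$ twice vanishes. Hadamard's inequality therefore gives

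$$
|\operatorname{Pf}|^2\le(1+2k\sqrt N)\prod_{a=1}^{2k}|\phi(\eta_a)|\,n(\eta_a).
$$

Insert this in (A.2). Since $2k\le N$,

$$
R_k\le2N\prod_{j=1}^k\frac{e^{2y_j^2}\operatorname{erfc}(\sqrt2y_j)\sqrt{4y_j^2+1}}{\sqrt{2\pi}}\ \sqrt{h(\zeta_j)} .
$$

Finally, $e^{u^2}\operatorname{erfc}(u)\le\min(1,1/(u\sqrt\pi))$ for $u>0$. The fraction above is thus at most $1$ when $y_j\le1$, and at most $\pi^{-1}(1+1/(8y_j^2))$ when $y_j\ge1$. This proves (A.1). □
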